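\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{qn}{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\sk}{\mathsf{sk}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\DEQ}{\mathsf{D}^{\mathrm{Eq}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inn}[1]{\langle #1 \rangle}

\title{The Zarankiewicz Problem for Constant-Cost Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many edges a bipartite graph with $n$ vertices on each side can have, if it contains no
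$K_{s,t}$ and adjacency can be decided by a randomized communication protocol of \emph{constant}
cost. For deterministic protocols with an \textsc{Equality} oracle the answer is known to be $O(n)$.
For randomized protocols, the examples we know of in the literature have $n^{1+o(1)}$ edges.

Our main results are that: the maximum for $K_{t,t}$-free graphs of cost $c$ is
$n^{2-\Theta(1/t+1/c)}$; for $C_4$-free graphs with $b$-bit adjacency sketches it is
$n^{3/2-\widetilde\Theta(1/b)}$; and, for all $t>(s-1)!$, constant-cost $K_{s,t}$-free graphs come
arbitrarily close to the K\H{o}v\'ari--S\'os--Tur\'an exponent $2-1/s$ without attaining it. The
constructions come from a decomposition theorem: the edges of any graph defined by boundedly many
bounded-degree equations over a field of order $Q=2^m$ can be split into $Q^\eps$ graphs of constant
cost.
\end{abstract}

\section{Introduction}

Two players share a source of random bits, each holds a vertex of a known bipartite graph, and they
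must decide whether their vertices are adjacent. For some families of graphs they can do this by
exchanging a number of bits that does not grow with the graph. Describing these \emph{constant-cost}
families is the goal of a recent line of work \cite{HHH23,HWZ22,HH24,GHR25,GHRS26}.

One basic way to measure the richness of a graph family is the Zarankiewicz problem: how dense can
its members be, if they contain no large complete bipartite subgraph? Here are three families with no
$K_{3,3}$, where $n$ is the number of vertices on each side:
\begin{enumerate}
\item Forests have $O(n)$ edges, and have constant cost because adjacency reduces to
\textsc{Equality};
\item Hypercubes have $\Theta(n\log n)$ edges, and have constant cost although adjacency does not
reduce to a constant number of \textsc{Equality} queries \cite{HHH23,HWZ22};
\item The point--line incidence graphs of the integer grid have polynomial average degree, and do
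not have constant cost \cite{GHRS26}.
\end{enumerate}
These examples suggest that constant cost might force such graphs to be nearly as sparse as forests.

In this paper we show that it does not. Projective planes, norm graphs and the other standard
algebraic constructions all have constant-cost subgraphs that keep an $n^{-\eps}$ fraction of their
edges. We also prove that, for $K_{s,t}$-free graphs of constant cost, the
K\H{o}v\'ari--S\'os--Tur\'an bound always improves by a polynomial factor, and we determine how this
factor depends on the cost.

\subsection{Motivation and Related Work}

K\H{o}v\'ari, S\'os and Tur\'an \cite{KST54} proved that a $K_{s,t}$-free graph has $O(n^{2-1/s})$
edges. This is tight when $t>(s-1)!$ \cite{ARS99}. For $s=t$, it combines with a random construction
to give the answer $n^{2-\Theta(1/t)}$.

Much smaller bounds hold for graphs of low complexity. Tomon \cite{Tom25} (see also \cite{BHT25})
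showed that a $K_{t,t}$-free graph whose biadjacency matrix has bounded $\gamma_2$-norm has $O(n)$
edges. This covers every graph in which adjacency is decided by constantly many \textsc{Equality}
queries. Constant randomized cost corresponds to boundedness of the \emph{approximate}
$\gamma_2$-norm (see \cite{HH24}). The hypercubes show that the linear bound does not extend to this
setting, but they miss it only by a logarithm. This leaves the following question.

\begin{qn}\label{q:balanced}
How many edges can a $K_{t,t}$-free graph of constant randomized cost have? Is it always
$n^{1+o(1)}$?
\end{qn}

\noindent
The sharper form of the Zarankiewicz problem fixes a small forbidden graph, such as $C_4=K_{2,2}$,
and asks for the exact exponent.

\begin{qn}\label{q:exact}
What is the best exponent for constant-cost graphs with no $C_4$, or more generally no $K_{s,t}$?
\end{qn}

\noindent
We have not seen these two questions stated in this form. The $C_4$-free case is, however, tied to an
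explicit open problem. Write $\DEQ(F)$ for the number of \textsc{Equality} queries that a
deterministic protocol needs for $F$.

\begin{qn}[\cite{CHHS23,GHR25,GHRS26}]\label{q:eq}
Is there a problem $F$ on $N$-bit inputs with constant randomized cost and $\DEQ(F)=\Omega(N)$?
\end{qn}

\noindent
The best bound recorded in \cite{GHRS26} is $\Omega(\sqrt N)$, due to G\"o\"os, Harms and Riazanov
\cite{GHR25}. A constant-cost $C_4$-free family with $n^{1+\Omega(1)}$ edges would answer
Question~\ref{q:eq}. Integer point--line incidence was the natural candidate, and it was ruled out by
G\"o\"os, Harms, Richter and Sofronova \cite{GHRS26}.

\subsection{Our Results}

We answer Question~\ref{q:balanced}, and we answer Question~\ref{q:exact} for all $t>(s-1)!$. An
\emph{$n\times n$ graph} is a bipartite graph with sides $A,B$ of size $n$. We use two measures of
cost:
\begin{enumerate}
\item $\R(G)$ is the least cost of a public-coin protocol that decides whether $x\in A$ and $y\in B$
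are adjacent, with error at most $1/3$. The output must be determined by the transcript and the coins.
\item $G$ has a \emph{sketch of size $b$} if there are a decoder $D:\zo^b\times\zo^b\to\zo$ and a
random map $\sk:A\cup B\to\zo^b$ such that, for each $x\in A$ and $y\in B$, the bit
$D(\sk(x),\sk(y))$ is the adjacency of $x$ and $y$ with probability at least $2/3$. The sketch is
\emph{one-sided} if it never errs on an edge.
\end{enumerate}
Let $z_c(n;s,t)$ be the maximum number of edges in a $K_{s,t}$-free $n\times n$ graph with
$\R(G)\le c$. Let $z^{\sk}_b(n;s,t)$ be the same maximum over graphs with a sketch of size $b$. All
of our constructions have one-sided sketches, and all of our upper bounds allow two-sided error.

\subsubsection{Complete Bipartite Subgraphs}

Our first theorem answers Question~\ref{q:balanced} to the precision with which the unrestricted
problem is understood.

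\begin{thm}\label{thm:balanced}
For all $t\ge17$ and $c\ge6200$, and all $n$ that are large enough in terms of $t$ and $c$,
\[
  z_c(n;t,t)=n^{2-\Theta(1/t+1/c)},
\]
where the constants hidden in $\Theta$ are absolute.
\end{thm}

\noindent
So cost $O(t)$ is already enough for $n^{2-O(1/t)}$ edges. Our second theorem answers
Question~\ref{q:exact}.

\begin{thm}\label{thm:exact}
Let $s\ge2$ and $t>(s-1)!$. There is a constant $C_s$ such that, for every sufficiently large fixed
$b$ and all sufficiently large $n$,
\[
  n^{2-\frac1s-\frac{C_s\log b}{b}}\;\le\; z^{\sk}_b(n;s,t)\;\le\;
  O\!\left(n^{2-\frac1s-\frac1{100b}}\right).
\]
The upper bound holds for all fixed $t\ge s\ge2$ and $b\ge1$.
\end{thm}

\noindent
Constant cost and constant sketch size are equivalent (Section~\ref{sec:protocols}). Therefore, for
every $\eps>0$, there are $C_4$-free graphs of constant cost with $n^{3/2-\eps}$ edges, while no
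constant-cost $C_4$-free family has $n^{3/2-o(1)}$ edges. The same holds for $K_{3,3}$ with exponent
$5/3$. The constructions are in Section~\ref{sec:constructions} and the upper bounds are in
Section~\ref{sec:upper}.

\subsubsection{Decomposing Algebraic Graphs}

Both constructions follow from a statement that does not mention forbidden subgraphs.

\begin{definition}
A bipartite graph with sides $A,B$ is \emph{$(r,d)$-algebraic} over a field $K$ if there are maps
$\phi_1,\dots,\phi_r:A\to K^d$ and $\psi_1,\dots,\psi_r:B\to K^d$ such that $x\in A$ and $y\in B$ are
adjacent exactly when $\inn{\phi_j(x),\psi_j(y)}=0$ for all $j\in[r]$.
\end{definition}

\noindent
Expanding into monomials shows that this includes every graph defined by $r$ polynomial equations of
bounded degree in a bounded number of variables.

\begin{thm}\label{thm:decomposition}
For all $r,d\ge1$ and $\eps>0$ there is a constant $b$ with the following property. If $G$ is
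$(r,d)$-algebraic over a field of order $Q=2^m$, then the edges of $G$ can be partitioned into at most
$Q^\eps$ spanning subgraphs, each with a one-sided sketch of size $b$.
\end{thm}

\noindent
The algebraic hypothesis cannot simply be dropped: a random graph of density $n^{-\alpha}$ has no
constant-cost subgraph with a superlinear number of edges (Proposition~\ref{prop:random}).

The idea of the proof is easiest to see over the integers. Suppose the players want to test an
equation $\sum_i x_iy_i\equiv0$ modulo an $m$-bit prime $p$. As an integer, the sum is a multiple
$zp$ where $z$ has about $m$ bits, and there are too many values of $z$ to consider one at a time.
Instead, Alice cuts each $x_i$ into $\ell$ digits $x_{i,a}$ of $m/\ell$ bits. Bob multiplies $y_i$ by
the place value of each digit and reduces modulo $p$ himself, obtaining $y_{i,a}$. The equation
becomes
\[
  \textstyle\sum_{i,a}x_{i,a}\,y_{i,a}=zp,
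\]
where $z$ now has only about $m/\ell$ bits. We sort the edges by the value of $z$. Each class is
defined by an integer identity with a constant number of terms. Such identities can be tested modulo
a random small prime \cite{CLV19}, but not with constant cost \cite{GHRS26}. We therefore replace the
integers by a function field with many rational places, where an identity can be tested at a random
place using constantly many bits.

Several ingredients are borrowed. Lifting multiplication from a place of large degree is the method
of Chudnovsky and Chudnovsky \cite{CC88}. Checking a short witness for an inner product at a random
point is the Merlin--Arthur protocol of Aaronson and Wigderson \cite{AW09}, which Rubinstein
\cite{Rub18} implemented with algebraic geometry codes. Turning a witness into a total function is in
the spirit of cheat sheets \cite{ABB16}; see also Wang and Wu \cite{WW26}. The Merlin--Arthur
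protocols shorten the witness because a long inner product has a short output. In our setting the
output is as long as the inputs, and we instead shorten the \emph{quotient} $z$.

\subsubsection{Further Consequences}

The following are proved in Section~\ref{sec:consequences}. The exponent in the first is the largest
possible up to $\eps$, by \cite{BS74}.

\begin{corollary}\label{cor:cycles}
For $k\in\{2,3,5\}$ and $\eps>0$, there are $C_{2k}$-free $n\times n$ graphs with
$\Omega(n^{1+1/k-\eps})$ edges and one-sided sketches of constant size.
\end{corollary}

\noindent
A set $S\subseteq\F_2^N$ is a \emph{Sidon set} if distinct pairs of elements of $S$ have distinct
sums. This forces $|S|=O(2^{N/2})$.

\begin{corollary}\label{cor:sidon}
For every $\eps>0$ there are Sidon sets $S\subseteq\F_2^N$ of size $\Omega(2^{(1/2-\eps)N})$ for which
membership can be decided, with one-sided error $1/3$, by a constant number of random non-adaptive
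parity queries.
\end{corollary}

\noindent
We also obtain a positive answer to Question~\ref{q:eq}, witnessed by a $C_4$-free graph.

\begin{corollary}\label{cor:eq}
For every $\eps\in(0,1/4)$ there is a $C_4$-free problem $F$ on $N$-bit inputs with $\R(F)=O(1)$,
$\gamma_2(F)=\Omega(2^{(1/4-\eps)N})$, and $\DEQ(F)=\Omega(N)$.
\end{corollary}

\subsection{Discussion and Open Problems}

Two quantitative gaps remain in Theorem~\ref{thm:exact}. The first is the factor $\log b$, which
comes from the size of the constant field. The second concerns interactive protocols: for cost $c$,
we only know that the loss in the exponent is between $\Omega(2^{-c})$ and $O_s(\log c/c)$. Can
interaction make the loss exponentially small?

Theorem~\ref{thm:exact} does not determine the exponent when $t\le(s-1)!$. Any extremal construction
in this range that is algebraic in characteristic two, over a field of order $n^{O(1)}$, transfers
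through Theorem~\ref{thm:decomposition}. We do not know whether constant-cost graphs approach the
unrestricted exponent for \emph{every} forbidden bipartite graph. We also do not know whether the loss
of $\eps$ in Corollary~\ref{cor:cycles} is necessary for $C_6$ and $C_{10}$, or whether
Theorem~\ref{thm:decomposition} holds over large prime fields.

\section{Preliminaries}

\subsection{Notation}

We write $\log$ for the binary logarithm and $[k]=\{1,\dots,k\}$. For sets $A'\subseteq A$ and
$B'\subseteq B$, we call $A'\times B'$ a \emph{rectangle} and write $e(A',B')$ for the number of edges
in it. We use the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST54} in the following form: if $G$ is
$K_{s,t}$-free, then every rectangle satisfies
\begin{equation}\label{eq:kst}
  e(A',B')\le t^{1/s}\,|A'|\,|B'|^{1-1/s}+s\,|B'|.
\end{equation}

\subsection{Protocols and Sketches}\label{sec:protocols}

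A sketch of size $b$ gives a protocol of cost $b+1$. Conversely, once its coins are fixed, a protocol
of cost $c$ accepts a disjoint union of at most $2^c$ rectangles. Letting each vertex record which of
these it lies in gives a sketch of size $2^c$. Adding isolated vertices to a graph increases the
sketch size by at most one bit.

\begin{lemma}\label{lem:coins}
Let $G$ be an $n\times n$ graph with $e$ edges, and consider a protocol or sketch for $G$. Run it $w$
times independently and take the majority. This errs on each pair with probability at most
$\eta=\exp(-w/18)$. For some choice of the coins, it rejects at most $4\eta e$ edges and accepts at
most $4\eta n^2$ non-edges.
\end{lemma}
\begin{proof}
The first statement is Hoeffding's inequality. By Markov's inequality, each of the two bounds in the
second statement fails with probability at most $1/4$.
\end{proof}

\subsection{Function Fields}

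We follow \cite{Sti09}. Let $F$ be a function field of genus $g$ with full constant field $\F_q$. For
a divisor $E$, let $\cL(E)$ be its Riemann--Roch space. We need these standard facts:
\begin{enumerate}
\item[(F1)] $\dim\cL(E)\ge\deg E+1-g$, with equality if $\deg E\ge2g-1$.
\item[(F2)] If $P_0$ is a rational place, then the zeros of a nonzero element of $\cL(kP_0)$ have
total degree at most $k$.
\item[(F3)] If $2g+1\le q^{(m-1)/2}(q^{1/2}-1)$, then $F$ has a place of degree $m$
\cite[Corollary 5.2.10]{Sti09}.
\end{enumerate}
Our function fields come from a tower of Garcia and Stichtenoth.

\begin{thm}[\cite{GS96}]\label{thm:gs}
Let $\ell$ be a prime power and $q=\ell^2$. There are function fields
$F_1\subseteq F_2\subseteq\cdots$ with full constant field $\F_q$ such that $F_1$ is rational, each
extension $F_{i+1}/F_i$ is Galois of degree $\ell$, the genus of $F_i$ is at most $\ell^i$, and
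$\ell^2-\ell$ rational places of $F_1$ split completely in every $F_i$.
\end{thm}

\noindent
Consecutive levels of this tower are too far apart for us. As in \cite{BR04}, we fill the gaps with
intermediate fields.

\begin{lemma}\label{lem:curves}
Let $h\ge\ell\ge2$ be powers of two and $q=\ell^2$. There is a function field with full constant field
$\F_q$, genus at most $h$, and at least $(\ell-1)h$ rational places.
\end{lemma}
\begin{proof}
Choose $i\ge1$ with $\ell^{i-1}\le h/\ell<\ell^i$. The Galois group of $F_{i+1}/F_i$ is a $2$-group,
so there is a field $F_i\subseteq F\subseteq F_{i+1}$ with $[F:F_1]=h/\ell$. The completely split
places give $(\ell^2-\ell)h/\ell=(\ell-1)h$ rational places of $F$. We have
$[F_{i+1}:F]=\ell^{i+1}/h$, so the Hurwitz genus formula gives
$(g(F)-1)\,\ell^{i+1}/h\le g(F_{i+1})-1<\ell^{i+1}$. Hence $g(F)\le h$.
\end{proof}

\section{Decomposing Algebraic Graphs}\label{sec:decomposition}

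In this section we prove Theorem~\ref{thm:decomposition}, in the following quantitative form.

\begin{thm}\label{thm:quantitative}
Let $\ell\ge64$ be a power of two, let $m\ge\ell^2$, and let $Q=\ell^{2m}$. The edges of any
$(r,d)$-algebraic graph over $\F_Q$ can be partitioned into at most $Q^{37r/\ell}$ spanning subgraphs,
each with a one-sided sketch of size $2r(d\ell+1)\log\ell$. The decoder depends only on $r$, $d$ and
$\ell$.
\end{thm}

\subsection{Lifting Multiplication}\label{sec:lifting}

Fix $\ell,m,Q$ as in the theorem and put $q=\ell^2$. Let $h$ be the least power of two with
$(\ell-1)h\ge8m$. Then $\ell\le h\le17m/\ell$. Lemma~\ref{lem:curves} gives a function field $F$ over
$\F_q$ with at least $8m$ rational places and genus
\[
  g\le17m/\ell\le m.
\]
Fix a rational place $P_0$, and let $\mathcal P$ be the set of the other rational places, so that
$|\mathcal P|\ge6m$. By (F3) there is a place $P_*$ of degree $m$. We identify its residue field with
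$K=\F_Q$, and write $\rho$ for the residue map at $P_*$.

Put $V_k=\cL(kP_0)$. Elements of $V_k$ are regular at $P_*$ and at every place of $\mathcal P$, and
$V_kV_{k'}\subseteq V_{k+k'}$. Let $u=\lceil m/\ell\rceil\le2m/\ell$, and define
\[
  V=V_{m+u+3g},\qquad Z=\{f\in V:\rho(f)=0\}.
\]
The space $Z$ plays the role of the multiples $zp$ in the introduction. The next lemma says that it is
small, and that elements of $V$ are easy to tell apart.

\begin{lemma}\label{lem:spaces}
We have $|Z|\le Q^{37/\ell}$. If $f,f'\in V$ are distinct and $P\in\mathcal P$ is uniformly random,
then $\Pr[f(P)=f'(P)]\le1/3$.
\end{lemma}
\begin{proof}
$Z$ is the Riemann--Roch space of $(m+u+3g)P_0-P_*$, which has degree $u+3g$. By (F1),
$\dim Z=u+2g+1\le37m/\ell$. Since $u+3g\le53m/\ell\le m$, (F2) shows that $f-f'$ vanishes on at most
$2m$ places of $\mathcal P$.
\end{proof}

\noindent
To cut a field element into short digits, we need suitable place values.

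\begin{lemma}\label{lem:digits}
If $U\subseteq K$ is an $\F_q$-subspace of dimension at least $m/\ell$, then there are
$\omega_1,\dots,\omega_\ell\in K$ with $\omega_1U+\dots+\omega_\ell U=K$.
\end{lemma}
\begin{proof}
Choose the $\omega_a$ independently and uniformly. Fix a nonzero $\F_q$-linear functional $\lambda$ on
$K$. As $\omega$ ranges over $K$, the map $x\mapsto\lambda(\omega x)$ ranges once over all linear
functionals on $K$. So $\lambda$ vanishes on $\omega_aU$ with probability $q^{-\dim U}$, and on all
$\ell$ of these spaces with probability at most $q^{-m}$. There are only $q^m-1$ choices of $\lambda$.
Hence, with positive probability, no nonzero functional vanishes on $\sum_a\omega_aU$.
\end{proof}

\begin{lemma}\label{lem:lift}
There are $\F_q$-linear maps $X_1,\dots,X_\ell:K\to V_{u+g}$ and $Y_1,\dots,Y_\ell:K\to V_{m+2g}$ such
that, for all $x,y\in K$, the function
\[
  x*y:=\sum_{a=1}^\ell X_a(x)\,Y_a(y)
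\]
belongs to $V$ and satisfies $\rho(x*y)=xy$.
\end{lemma}
\begin{proof}
Since $u+g\le19m/\ell<m$, (F2) shows that $\rho$ is injective on $V_{u+g}$. By (F1), the space
$U=\rho(V_{u+g})$ has dimension at least $u+1$. Take $\omega_1,\dots,\omega_\ell$ from
Lemma~\ref{lem:digits}. The linear map $(f_1,\dots,f_\ell)\mapsto\sum_a\omega_a\rho(f_a)$ from
$V_{u+g}^\ell$ to $K$ is onto. Let $(X_1,\dots,X_\ell)$ be a linear right inverse of it.

By (F1), $V_{m+2g}$ has dimension $m+g+1$. The kernel of $\rho$ on this space is
$\cL((m+2g)P_0-P_*)$, which has dimension $g+1$. So $\rho$ maps $V_{m+2g}$ onto $K$. Let $\sigma$ be a
linear right inverse, and put $Y_a(y)=\sigma(\omega_ay)$. Then $x*y\in V_{m+u+3g}$, and
\[
  \rho(x*y)=\sum_a\rho(X_a(x))\,\omega_ay=xy.\qedhere
\]
\end{proof}

\subsection{The Partition and the Sketch}

\begin{proof}[Proof of Theorem~\ref{thm:quantitative}]
Let $G$ be defined by the maps $\phi_j,\psi_j$. For $x\in A$, $y\in B$ and $j\in[r]$, put
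\[
  f_j(x,y)=\sum_{i=1}^d\phi_j(x)_i*\psi_j(y)_i\in V.
\]
By Lemma~\ref{lem:lift}, $\rho(f_j(x,y))=\inn{\phi_j(x),\psi_j(y)}$. So $xy$ is an edge of $G$ if and
only if $f_j(x,y)\in Z$ for every $j$. For $z=(z_1,\dots,z_r)\in Z^r$, let $G_z$ be the graph on
$A\cup B$ with edge set
\[
  \{(x,y)\in A\times B: f_j(x,y)=z_j\text{ for all }j\in[r]\}.
\]
These graphs partition the edges of $G$. There are at most $Q^{37r/\ell}$ of them, by
Lemma~\ref{lem:spaces}.

To sketch $G_z$, choose $P\in\mathcal P$ uniformly at random. For each $j\in[r]$, the sketch of
$x\in A$ lists $z_j(P)$ and the $d\ell$ values $X_a(\phi_j(x)_i)(P)$. The sketch of $y\in B$ lists the
$d\ell$ values $Y_a(\psi_j(y)_i)(P)$, padded to the same length. Each value is an element of $\F_q$
and takes $2\log\ell$ bits, so the size is as claimed. The decoder accepts if
\[
  \sum_{i=1}^d\sum_{a=1}^\ell X_a(\phi_j(x)_i)(P)\cdot Y_a(\psi_j(y)_i)(P)=z_j(P)
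  \qquad\text{for all }j\in[r].
\]
The left side equals $f_j(x,y)(P)$, so every edge of $G_z$ is accepted. If $xy$ is not an edge of
$G_z$, whether or not it is an edge of $G$, then $f_j(x,y)$ and $z_j$ are distinct elements of $V$ for
some $j$. By Lemma~\ref{lem:spaces}, the decoder accepts with probability at most $1/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomposition}]
Choose a power of two $\ell\ge64$ with $74r\log\ell/\ell\le\eps$. If $m<\ell^2$, we use a single part,
and each vertex writes down its $r$ vectors in at most $rd\ell^2$ bits. Otherwise, note that $\F_Q$ is
a subfield of the field of order $\ell^{2m}=Q^{2\log\ell}$, so $G$ is also $(r,d)$-algebraic over that
field. Theorem~\ref{thm:quantitative} gives at most $Q^{74r\log\ell/\ell}\le Q^\eps$ parts.
\end{proof}

\section{Dense Graphs of Constant Cost}\label{sec:constructions}

In this section we prove the lower bounds in Theorems~\ref{thm:balanced} and \ref{thm:exact}, and then
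the corollaries. Each construction starts from an algebraic graph that avoids the forbidden subgraph,
and keeps the largest part of its decomposition.

\subsection{Graphs with No $K_{t,t}$}

We use random vectors and the orthogonality relation. Avoiding bicliques by choosing vectors that
evade subspaces is a known device, see e.g.~\cite{BK03}.

\begin{lemma}\label{lem:balanced-lower}
For every fixed $k\ge2$, we have $z_{3100k}(n;8k+1,8k+1)=\Omega(n^{2-2/k})$.
\end{lemma}
\begin{proof}
Let $t=8k+1$ and $\ell=64$. Let $Q=\ell^{2m}$ be as large as possible subject to $n_0:=Q^k\le n$. Then
$n_0=\Omega(n)$, and $m\ge\ell^2$ when $n$ is large. Take two sides of $n_0$ vertices, give each vertex
an independent uniform vector in $\F_Q^{4k}$, and join two vertices on opposite sides if their vectors
are orthogonal.

Call the outcome \emph{bad} if the vectors of some $t$ vertices on one side lie in a subspace of
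dimension $2k$. There are at most $Q^{8k^2}$ such subspaces, so the probability of a bad outcome is at
most
\[
  2\cdot Q^{8k^2}\cdot Q^{kt}\cdot Q^{-2kt}=2Q^{-k}.
\]
The two sides of a $K_{t,t}$ span orthogonal subspaces, and one of these has dimension at most $2k$.
So an outcome that is not bad is $K_{t,t}$-free. Each pair is an edge with probability at least $1/Q$.
Hence some outcome is not bad and has at least $n_0^2(Q^{-1}-2Q^{-k})\ge n_0^2/(2Q)$ edges.

This graph is $(1,4k)$-algebraic. By Theorem~\ref{thm:quantitative}, it has a subgraph with a sketch of
size $12(256k+1)$ and at least
\[
  \frac{n_0^2}{2Q^{1+37/64}}\ge\frac{n_0^2}{Q^2}=n_0^{2-2/k}
\]
edges. After adding isolated vertices, the cost is at most $3072k+14\le3100k$.
\end{proof}

\noindent
Taking $k=\lfloor\min\{(t-1)/8,\,c/3100\}\rfloor$ gives the lower bound in
Theorem~\ref{thm:balanced}, since $k\ge2$ and $1/k=O(1/t+1/c)$.

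\subsection{Graphs with No $K_{s,t}$}

Let $Q$ be a power of two and let $\mathrm N:\F_{Q^{s-1}}\to\F_Q$ be the norm. The bipartite
\emph{projective norm graph} has both sides equal to $\F_{Q^{s-1}}\times(\F_Q\setminus\{0\})$, and
$(\xi,x)$ is adjacent to $(\zeta,y)$ when $\mathrm N(\xi+\zeta)=xy$. Alon, R\'onyai and Szab\'o
\cite{ARS99} proved that any $s$ vertices on one side have at most $(s-1)!$ common neighbours. (For
$s=2$ this is immediate from the equation $\xi+\zeta=xy$.)

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:exact}]
In a basis of $\F_{Q^{s-1}}$ over $\F_Q$, the norm is a determinant of order $s-1$ whose entries are
linear forms. So $\mathrm N(\xi+\zeta)-xy$ is a polynomial of degree at most $s$ in the $s$ coordinates
of $(\xi,x)$. The graph is therefore $(1,d)$-algebraic with $d=\binom{2s}{s}$. Each side has
$Q^{s-1}(Q-1)\le Q^s$ vertices, and each vertex has degree $Q^{s-1}-1$. So there are at least
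$Q^{2s-1}/4$ edges.

Let $\ell$ be the largest power of two with $2(d\ell+1)\log\ell+1\le b$. When $b$ is large we have
$\ell\ge64$ and $\ell=\Omega_s(b/\log b)$. Take $Q=\ell^{2m}$ as large as possible subject to
$Q^s\le n$, so that $Q^s=\Omega(n)$. Theorem~\ref{thm:quantitative} gives a subgraph with at least
\[
  Q^{2s-1-37/\ell}/4=\Omega\!\left(n^{2-\frac1s-\frac{37}{s\ell}}\right)
\]
edges. After adding isolated vertices, it has a sketch of size $b$. For large $n$, the constant factor
is absorbed by increasing $C_s$.
\end{proof}

\subsection{Cycles, Sidon Sets, and Equality Queries}\label{sec:consequences}

\begin{proof}[Proof of Corollary~\ref{cor:cycles}]
We use Wenger's graphs \cite{Wen91}. Let $Q$ be the largest power of two with $Q^k\le n$. Consider the
incidence graph between the points $p\in\F_Q^k$ and the $Q^k$ lines
\[
  \{p: p_{j+1}=\tau^jp_1+c_j\text{ for }j\in[k-1]\},\qquad \tau,c_1,\dots,c_{k-1}\in\F_Q.
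\]
It has $Q^{k+1}$ edges and is $(k-1,3)$-algebraic.

We recall why it has no $C_{2k}$. Such a cycle gives a relation
$\sum_{i=1}^k\alpha_i(1,\tau_i,\dots,\tau_i^{k-1})=0$ with all $\alpha_i\ne0$, where $\tau_i$ is the
parameter of the $i$th line. Cyclically consecutive $\tau_i$ are different, because distinct parallel
lines do not meet. By the Vandermonde determinant, every value that occurs among the $\tau_i$ occurs at
least twice. For $k\le5$ this means that two values alternate, which forces $k=4$.

Now apply Theorem~\ref{thm:decomposition}, keep the largest part, and add isolated vertices.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sidon}]
Work in the setting of Section~\ref{sec:lifting}, with $37/\ell\le\eps$. The set
$T=\{(x,x^3):x\in K\}$ is a Sidon set in $K^2$. Indeed, for $x\ne x'$, the values of $x+x'$ and
$x^3+x'^3$ determine $xx'$, and hence $\{x,x'\}$.

Put $f(x,y)=x*x^2+1*y\in V$, so that $\rho(f(x,y))=x^3+y$. The sets $S_z=\{(x,y):f(x,y)=z\}$, for
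$z\in Z$, partition $T$. One of them has size at least $Q^{1-\eps}$. To test membership in it, compare
$f(x,y)(P)$ with $z(P)$ at a random $P\in\mathcal P$. This needs only the $3\ell$ values $X_a(x)(P)$,
$Y_a(x^2)(P)$ and $Y_a(y)(P)$. These are $\F_2$-linear functions of $(x,y)$, so $6\ell\log\ell$ parity
queries suffice. The error is one-sided and at most $1/3$, by Lemma~\ref{lem:spaces}.

For general large $N$, choose $m$ so that $K^2$ embeds in $\F_2^N$ with codimension less than
$4\log\ell$, and query the remaining coordinates directly.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eq}]
Let $F$ be the graph from Corollary~\ref{cor:cycles} with $k=2$ and $n=2^N$. Its degeneracy is
$\Omega(n^{1/2-\eps})$. Tomon \cite{Tom25} proved that a $C_4$-free Boolean matrix of degeneracy
$\Delta$ has $\gamma_2$-norm $\Theta(\sqrt\Delta)$. Every Boolean matrix satisfies
$\DEQ(F)\ge\frac12\log\gamma_2(F)$ \cite{HHH23}. Both bounds follow.
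\end{proof}

\noindent
The subgraphs in our decompositions are far from typical. Esperet, Harms and Kupavskii \cite{EHK22}
proved that a subgraph-closed class containing a graph of arboricity $k$ requires sketches of size
$\Omega(k)$, when one decoder serves the whole class. Applied to the graphs of
Corollary~\ref{cor:cycles}, this gives $C_4$-free graphs whose induced subgraphs have sketches of
constant size, while their subgraphs require size $\Omega(n^{1/2-\eps})$.

\section{Upper Bounds}\label{sec:upper}

In this section we complete the proofs of Theorems~\ref{thm:balanced} and \ref{thm:exact}. In both
cases we reduce the error to a small power of $1/n$, fix the coins, and apply \eqref{eq:kst} inside the
accepted rectangles. Throughout, $e$ is the number of edges, and implied constants may depend on
$s,t,b,c$.

\subsection{Interactive Protocols}

The next lemma is the standard corruption argument of Yao \cite{Yao83}.

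\begin{lemma}\label{lem:balanced-upper}
For fixed $t\ge2$ and $c\ge1$, we have $z_c(n;t,t)=O(n^{2-1/(14c)})$.
\end{lemma}
\begin{proof}
Write $e=pn^2$ with $p>0$. Apply Lemma~\ref{lem:coins} with $w=\lceil18\ln(8/p)\rceil$, so that
$\eta\le p/8$. The accepted pairs form a disjoint union of at most $2^{wc}\le2^c(8/p)^{13c}$
rectangles. Together these contain at least $e/2$ edges and at most $3e/2$ pairs. The rectangles of
edge density less than $1/6$ therefore contain at most $e/4$ edges. So some rectangle of density at
least $1/6$ contains at least $e/(4\cdot2^{wc})$ edges, and both of its sides have size at least
$pn/(4\cdot2^{wc})$.

By \eqref{eq:kst}, a $K_{t,t}$-free rectangle of density at least $1/6$ has a side of size at most
$t\cdot12^t$. Hence $p^{13c+1}=O(1/n)$, which gives $p=O(n^{-1/(14c)})$.
\end{proof}

\noindent
We also have $z_c(n;t,t)=O(n^{2-1/t})$ by \eqref{eq:kst}. Since
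$\max\{\frac1t,\frac1{14c}\}\ge\frac1{28}(\frac1t+\frac1c)$, this completes the proof of
Theorem~\ref{thm:balanced}.

\subsection{Sketches}

For the exact exponent we need a saving on top of $n^{2-1/s}$. It comes from the fact that, for a
sketch, the sides of the rectangles can be chosen to partition $A$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:exact}]
Apply Lemma~\ref{lem:coins} with $w=\lfloor\log n/(4b)\rfloor$. Since $72\ln2<50$, we have
$\eta=O(n^{-1/(50b)})$, and we may assume $\eta\le1/8$. Partition $A$ into classes $A_1,\dots,A_M$
according to the $w$ sketches of each vertex, where $M\le2^{wb}\le n^{1/4}$. All vertices of $A_i$ are
accepted with the same set $B_i\subseteq B$. Thus
\[
  \sum_ie(A_i,B_i)\ge e/2,\qquad\sum_i|A_i||B_i|\le e+4\eta n^2.
\]
Apply \eqref{eq:kst} to each $A_i\times B_i$, and then Jensen's inequality with weights $|A_i|/n$:
\[
  \frac e2\le t^{1/s}\sum_i|A_i||B_i|^{1-1/s}+sMn
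  \le t^{1/s}\,n\left(\frac{e+4\eta n^2}{n}\right)^{1-1/s}+sn^{5/4}.
\]
If $e\ge4\eta n^2$, this gives $e/n=O((e/n)^{1-1/s}+n^{1/4})$, and so $e=O(n^{5/4})$. Otherwise it
gives
\[
  e=O\!\left(n^{2-1/s}\,\eta^{1-1/s}+n^{5/4}\right).
\]
Since $1-1/s\ge1/2$ and $2-\frac1s-\frac1{100b}>\frac54$, in both cases
$e=O(n^{2-1/s-1/(100b)})$.
\end{proof}

\noindent
Combined with Section~\ref{sec:protocols}, this yields $z_c(n;s,t)=O(n^{2-1/s-2^{-c}/100})$.

\subsection{Random Graphs}

Finally, we show that Theorem~\ref{thm:decomposition} has no analogue for arbitrary graphs. We use the
standard conversion of sketches into deterministic labels \cite{HWZ22}.

\begin{proposition}\label{prop:random}
Fix $\alpha\in(0,1)$ and $b\ge1$. Let $G$ be the random $n\times n$ graph with edge probability
$n^{-\alpha}$. With probability $1-o(1)$, every spanning subgraph of $G$ with a sketch of size $b$ has
at most $61bn/\alpha$ edges.
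\end{proposition}
\begin{proof}
With $w=\lceil37\ln n\rceil$ repetitions, a sketch errs on each pair with probability less than
$n^{-2}$. So some outcome is correct on all pairs. A graph with a sketch of size $b$ is therefore
determined by its decoder and $2nwb$ further bits. For large $n$, there are at most
$2^{4^b+2nwb}\le n^{60bn}$ such graphs. Each one with more than $61bn/\alpha$ edges is a subgraph of
$G$ with probability at most $n^{-61bn}$, and a union bound finishes the proof.
\end{proof}

\end{document}
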